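\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CVaR}{\mathrm{CVaR}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{On the Minimization of Makespan for Adaptive Stochastic\\
Load Balancing on Unrelated Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies the assignment of jobs with independent random sizes
to $m$ unrelated machines, where each size is observed once the job has
been assigned. The objective is to minimize the expected maximum load
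over all history-dependent randomized policies. The best known
approximation ratio is $O(\log m/\log\log m)$. It is attained by a
non-adaptive policy, and no such policy can do better. We break this
barrier with a polynomial-time adaptive policy of ratio $O(\log\log m)$,
for arbitrary finitely supported size distributions. After linearizing
the objective at a threshold, we condition the occupation measure of an
optimal policy on independent tail events, one for each machine. This
gives a random family of small linear programs that bounds the optimum
from below. A second inequality shows that a scheduler who re-solves
these programs meets instances that are no harder on average. We then
round their solutions so that the density of unassigned jobs is squared
in every pass. The result extends to the conditional value-at-risk (CVaR)
of the maximum load at level $\alpha$, with ratio
$O(\log\log(m/(1-\alpha)))$. Examples illustrate the main steps.
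\end{abstract}

\noindent\textbf{Keywords:} stochastic load balancing; unrelated
machines; adaptive policy; occupation measure; CVaR; approximation
algorithm

\section{Introduction}

Uncertain workloads are a basic difficulty in operating shared resources.
Consider an operator who distributes jobs over servers with different
hardware. A job may be cheap on one server and expensive on another, and
its actual demand becomes known only after it has been placed. The
operator wants to keep the largest load, called the makespan, small. If a
server receives several unexpectedly large jobs, the remaining work should
be steered elsewhere. However, some of that work may have nowhere else to
go, and the operator has to allow for this in advance. This is the problem
of adaptive stochastic load balancing on unrelated machines. It is a
Markov decision process (MDP) with exponentially many states, and we look
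for an efficient policy that is close to optimal.

Most of the literature concerns non-adaptive policies, which fix the whole
assignment at the start. \citet{KRT} approximate the best such policy
within a constant factor on identical machines, and \citet{GI} improve the
guarantee for special distributions. \citet{GKNS} obtain a constant factor
on unrelated machines. Extensions to other norms of the load vector are
due to \citet{Mol} and \citet{IS}, and a two-stage model with machine
reservations is studied by \citet{AGIOS}.

The best adaptive policy is a much stronger benchmark. Already on $m$
identical machines, it can outperform every non-adaptive policy by a
factor $\Omega(\log m/\log\log m)$ \citep{GKNS}. On identical machines,
list scheduling is within a factor $2$ of this benchmark \citep{Graham},
and a restricted form of adaptivity suffices for $O(\log\log m)$
\citep{SS}. The closest work to ours is that of \citet{EGMMZ}. They give an
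adaptive constant-factor approximation for machines that differ only in
speed. For unrelated machines, they give a non-adaptive policy of ratio
$O(\log m/\log\log m)$, which matches the gap above. Any improvement must
therefore use adaptivity. To the best of our knowledge, it has remained
open whether an efficient policy can achieve one. The usual linear program
of expected loads is no help here, since it can itself be wrong by the same
factor (Example~\ref{ex:private}).

In this paper, we answer this question affirmatively and improve the ratio
exponentially, to $O(\log\log m)$. We do not obtain a constant factor, and
whether one is possible remains open.

Our approach resembles the method that \citet{XYG} use to maximize the
long-run conditional value-at-risk (CVaR) of an MDP. They fix the threshold
in the formula of \citet{RU} to make a tail criterion linear. They then
replace history-dependent policies by occupation measures, justify the
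replacement by two opposing inequalities, and extract from a linear
program a solution with very little randomization. Our proof has similar steps,
but a single occupation measure carries too little information for our
problem. We use its conditional versions, given which machines have been
unlucky. The main observation is that these tail events can be chosen to
be \emph{independent} across machines, although the loads of an adaptive
policy are strongly dependent.

Several ingredients are borrowed. Truncation and effective sizes
come from \citet{Hui} and \citet{KRT}, and \citet{GKNS} let the parameter of
the effective size depend on the machine. \citet{EGMMZ} derive linear
constraints from an adaptive policy. We use the rounding theorem of
\citet{ST}. Rounds with a doubly exponential decrease of the remaining work
appear for identical machines in \citet{SS}. Conditional laws of an optimal
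solution are used for online problems by \citet{KMPS}.

We make three contributions. First, we construct a lower bound on the
adaptive optimum that is the expected value of a small random linear
program (Theorem~\ref{thm:relax}). Second, we turn this bound into a
polynomial-time policy of ratio $O(\log\log m)$ (Theorem~\ref{thm:main}).
Third, we extend the guarantee from the mean of the makespan to its CVaR
(Theorem~\ref{thm:cvar}).

Section~\ref{sec:pre} defines the problem and collects the tools.
Section~\ref{sec:exist} proves the two inequalities on which the analysis
rests. Section~\ref{sec:alg} presents the policy, and Section~\ref{sec:ext}
treats the CVaR criterion. Section~\ref{sec:ex} gives examples, and
Section~\ref{sec:con} concludes.

\section{Preliminaries and Definitions}\label{sec:pre}

We first recall CVaR and effective sizes, and then define the model and
the optimality criteria. Throughout, $\log$ is to base $2$ and
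$[z]^+=\max\{z,0\}$.

\subsection{CVaR and Effective Size}

For a bounded random variable $\xi\ge0$ and $\alpha\in[0,1)$, we have
\citep{RU}
\begin{equation}\label{eq:RU}
\CVaR_\alpha(\xi)=\min_{y\ge0}\Big\{y+\frac{1}{1-\alpha}\E[\xi-y]^+\Big\}.
\end{equation}
In particular, $\E\xi=\CVaR_0(\xi)\le\CVaR_\alpha(\xi)\le\E\xi/(1-\alpha)$.
In its dual form, $\CVaR_\alpha(\xi)$ is the largest value of $\E[L\xi]$
over densities $L\le1/(1-\alpha)$. Reweighting by such a density amounts to
conditioning on an event of probability $1-\alpha$, defined with the help
of an extra coin.

For a random variable $Y\in[0,1]$ and $\theta>0$, the \emph{effective size}
is
\[
\beta_\theta(Y):=\frac1\theta\log\E\,2^{\theta Y}.
\]
It lies in $[0,1]$ and is nondecreasing in $\theta$. Since $2^Y\le1+Y$, we
also have $\beta_1(Y)\le1.45\,\E Y$.

\subsection{Adaptive Load Balancing}\label{sec:model}

There are $m$ machines and $n$ jobs. Job $j$ has size $X_{ij}\ge0$ on
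machine $i$, and sizes of different jobs are independent. Each $X_{ij}$ has
finite support, and its law is given as a list of rational values and
probabilities. A \emph{policy} repeatedly selects an unassigned job $j$ and
a machine $i$, assigns $j$ to $i$ irrevocably, and observes $X_{ij}$. Its
choices may depend on the whole history and on private randomness. The
\emph{load} of a machine is the total size assigned to it, and $M^\sigma$
denotes the final maximum load under policy $\sigma$. This is the model of
\citet{EGMMZ}.

It is convenient to let a procedure \emph{run} a job more than once, and
to draw an independent sample of $X_{ij}$ each time $j$ is run on $i$. Any
procedure that runs every job at least once defines a policy. The first
run of a job is its real assignment, and later runs are simulated by
sampling. The observations have the same law in both descriptions, and the
real loads are at most the loads of the procedure. We will therefore
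analyze procedures only.

We use the following result as a black box.

\begin{lem}[\citealp{ST}]\label{lem:ST}
Let sizes $w_{ij}\in[0,1]$ and costs $c_{ij}\ge0$ be given. Suppose that
$x\ge0$ satisfies $\sum_i x_{ij}=1$ for all $j$ and
$\sum_j x_{ij}w_{ij}\le T$ for all $i$. Then one can find in polynomial
time an assignment, using only pairs with $x_{ij}>0$, with total size at
most $T+1$ on each machine and total cost at most $\sum_{i,j}x_{ij}c_{ij}$.
\end{lem}

\subsection{Definition of the Optimality Criteria}

\begin{definition}
The adaptive optimum and its CVaR version are
\[
\OPT:=\min_\sigma\E M^\sigma,\qquad
\OPT_\alpha:=\min_\sigma\CVaR_\alpha(M^\sigma),
\]
where $\sigma$ ranges over all history-dependent randomized policies.
\end{definition}

Let $\Lambda:=\sum_j\min_i\E X_{ij}$. The \emph{greedy rule} puts each job
on a machine that minimizes its expected size. It has expected total load
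$\Lambda$, and no policy has less. Hence
\begin{equation}\label{eq:range}
\Lambda/m\le\OPT\le\Lambda,\qquad
\Lambda/m\le\OPT_\alpha\le\Lambda/(1-\alpha).
\end{equation}
We assume $\Lambda>0$, since otherwise the greedy rule is optimal. We also
assume $m\ge4$, which can be arranged by adding machines on which all jobs
are prohibitively large.

\section{Existence of Robust Fractional Assignments}\label{sec:exist}

Fix a threshold $\tau>0$ and an integer $R\ge\log\log m$, and put
$W:=2^{2^R}\ge m$. As in \eqref{eq:RU}, we split each size at the threshold:
\begin{equation}\label{eq:split}
X_{ij}=\tau Y_{ij}+[X_{ij}-\tau]^+,\qquad
Y_{ij}:=\min\{X_{ij}/\tau,1\},\qquad
e_{ij}:=\E[X_{ij}-\tau]^+/\tau .
\end{equation}
We call $Y_{ij}$ the \emph{truncated size} and $[X_{ij}-\tau]^+$ the
\emph{excess}. The makespan is at most $\tau$ times the maximum truncated
load, plus the total excess. The expected total excess is linear in the
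occupation measure of the policy.

For each \emph{level} $r\in\{0,\dots,R+1\}$, let $\theta_r:=2^r$ and
$\beta^r_{ij}:=\beta_{\theta_r}(Y_{ij})$. We compute rational numbers
$b^r_{ij}$, nondecreasing in $r$, with
\[
\beta^r_{ij}\le b^r_{ij}\le\min\{1,\ \beta^r_{ij}+1/n\}.
\]

\begin{definition}\label{def:LP}
For a level vector $u\in\{0,\dots,R+1\}^m$, consider the linear program
\begin{equation}\label{eq:LP}
\min_{x\ge0}\ \sum_{i,j}x_{ij}e_{ij}\quad\text{s.t.}\quad
\sum_i x_{ij}=1\ \ \forall j,\qquad
\sum_j x_{ij}b^{u_i}_{ij}\le7\ \ \forall i .
\end{equation}
Set $v(u):=1$ if it is infeasible or if some $u_i$ equals $R+1$. Otherwise
let $v(u)$ be the smaller of $1$ and its optimal value. Let $\pi$ be the law
of a level vector with independent coordinates such that
\[
\PP(u_i\ge r)=\delta_r:=2^{-4\theta_r},\qquad 1\le r\le R+1,
\]
and put $\bar v(\tau):=\E_{u\sim\pi}\,v(u)$.
\end{definition}

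The function $v$ is nondecreasing in every coordinate. A machine at a high
level may only take jobs that would fit even if it were very unlucky. We
write $p_r$ for the probability that $u_i=r$ under $\pi$. Thus
$p_0=1-2^{-8}$, and $p_r\le\delta_r$ for $r\ge1$.

Take any policy, and stop it immediately after the first assignment that
brings a load above $\tau$, if there is one. Let $S_i$ and $B_i^r$ be the
sums of $Y_{ij}$ and of $\beta^r_{ij}$ over the jobs assigned to machine $i$
in this \emph{stopped run}. Note that $S_i\le2$. The next lemma finds a
copy of $\pi$ inside the run.

\begin{lem}\label{lem:couple}
One can define a level vector $u$ jointly with the stopped run so that $u$
has law $\pi$ and $\E[B_i^{u_i}\mid u]\le3$ for every machine $i$.
\end{lem}

\begin{proof}
Regard $S_i$ and $B_i^r$ as processes along the run. A pair $(i,j)$ is
selected before $X_{ij}$ is seen, so
\[
L_i^r:=2^{\theta_r(S_i-B_i^r)}
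\]
is a martingale with initial value $1$, and $L_i^r\le2^{2\theta_r}$. Define
\[
Q_i^r:=p_rL_i^r\quad(r\ge1),\qquad Q_i^0:=1-\sum_{r\ge1}Q_i^r .
\]
Since $\sum_{r\ge1}2^{-2\theta_r}<1$, the numbers $Q_i^0,\dots,Q_i^{R+1}$
always form a probability vector. Each $Q_i^r$ is a martingale that starts
at $p_r$ and changes only when machine $i$ is used. Every assignment uses
just one machine. Consequently, a product of such martingales belonging to
distinct machines is again a martingale.

Given the stopped run, draw the $u_i$ independently, with $u_i=r$ having
the final value of $Q_i^r$ as its probability. A vector $u$ then has
probability $\E\prod_iQ_i^{u_i}=\prod_ip_{u_i}$, so its law is $\pi$.
Conditionally on $u$, the run has density $\prod_iQ_i^{u_i}/p_{u_i}$ with
respect to its original law.

Fix $u$ and $i$, and let $K:=\prod_{i'\ne i}Q_{i'}^{u_{i'}}/p_{u_{i'}}$.
This is a nonnegative martingale of mean $1$. If $u_i=r\ge1$, then
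$\E[L_i^rK]=1$ and $L_i^r\le2^{-\theta_r(B_i^r-2)}$. Since
$z2^{-\theta_rz}\le1$ for $z\ge0$, we get
\[
\E[B_i^r\mid u]=\E[B_i^rL_i^rK]
\le2\,\E[L_i^rK]+\E\big[[B_i^r-2]^+L_i^rK\big]\le2+\E K=3 .
\]
If $u_i=0$, let $A_i$ be the sum of $\E Y_{ij}$ over the jobs assigned to
$i$. The martingale $S_i-A_i$ changes only when machine $i$ is used. Hence
$(S_i-A_i)K$ is a martingale, and $\E[A_iK]=\E[S_iK]\le2$. Using
$Q_i^0\le1$ and $B_i^0\le1.45A_i$, we obtain
$\E[B_i^0\mid u]\le2.9/p_0<3$.
\end{proof}

\begin{remark}
Conditioning on $\{u_i=r\}$, for $r\ge1$, reweights the run by
$L_i^r\le1/p_r$. This is a feasible density in the dual form of
$\CVaR_{1-p_r}(S_i)$. The lemma says that such tail events can be selected
for all machines at once, independently of each other.
\end{remark}

We can now prove the first inequality, which bounds $\bar v$ by the tail of
any policy.

\begin{thm}\label{thm:relax}
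For every policy $\sigma$ and every $\tau>0$,
\[
\bar v(\tau)\le\frac2\tau\,\E\big[M^\sigma\one\{M^\sigma>\tau\}\big]+mW^{-8}.
\]
\end{thm}

\begin{proof}
Write $M=M^\sigma$ and take $u$ from Lemma~\ref{lem:couple}. On the event
$\{M\le\tau\}$, the stopped run assigns all jobs. Let $\Xi$ be the sum of
$e_{ij}$ over the assignments of the stopped run. Then $\tau\E\Xi$ is the
expected total excess of that run. Only its last job can have positive
excess, so $\tau\E\Xi\le\E[M-\tau]^+$.

Suppose that $\PP(M\le\tau\mid u)\ge1/2$. Consider the conditional
occupation measure
\[
x_{ij}:=\PP(j\text{ is assigned to }i\mid u,\ M\le\tau).
\]
It satisfies $\sum_ix_{ij}=1$. By Lemma~\ref{lem:couple},
\[
\sum_jx_{ij}b^{u_i}_{ij}\le1+\E[B_i^{u_i}\mid u,\ M\le\tau]\le7 .
\]
So $x$ is feasible for \eqref{eq:LP}, and its cost is at most
$2\E[\Xi\mid u]$. Since $v\le1$, it follows that for every $u$,
\[
v(u)\le2\E[\Xi\mid u]+2\PP(M>\tau\mid u)+\one\{\max_iu_i=R+1\}.
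\]
Take expectations, and use $\delta_{R+1}=W^{-8}$ together with
$[M-\tau]^++\tau\one\{M>\tau\}=M\one\{M>\tau\}$.
\end{proof}

The second inequality goes the other way: it bounds by $\bar v$ what our
own scheduler will meet. The scheduler keeps a \emph{score} $Z_i>0$ for each
machine, initially $1$. The \emph{current level} $u_i$ is the largest
$r\in\{1,\dots,R+1\}$ such that $Z_i$ has at some time been at least
$1/\delta_r$, and is $0$ if there is none. Levels never decrease.

\begin{lem}\label{lem:transfer}
Suppose that the scores evolve for a bounded number of steps, adapted to
some filtration. Suppose that in each step at most one score $Z_i$ changes,
that $i$ is determined by the past, and that the new value satisfies
$\E[Z_i'\mid\text{past}]\le Z_i$. Then the final level vector $u^{\rm fin}$
satisfies $\E\,v(u^{\rm fin})\le\bar v(\tau)$.
\end{lem}

\begin{proof}
For $r\ge1$, let $q_i^r:=1$ if $u_i\ge r$, and $q_i^r:=\delta_rZ_i<1$
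otherwise. These numbers are nonincreasing in $r$. Let $\tilde u$ have
independent coordinates with $\PP(\tilde u_i\ge r)=q_i^r$, and define
$\Phi(q):=\E\,v(\tilde u)$. Initially $\Phi(q)=\bar v(\tau)$. At all times
$\tilde u\ge u$, so $\Phi(q)\ge v(u)$.

Consider a step on machine $i$. If $u_i\ge r$ before the step, then $q_i^r$
stays equal to $1$. Otherwise its new value is $\min\{1,\delta_rZ_i'\}$,
whose conditional mean is at most $q_i^r$. With the other machines fixed,
$\Phi$ is affine in $(q_i^r)_r$. The coefficient of $q_i^r$ is
$\E[v(r,\tilde u_{-i})-v(r-1,\tilde u_{-i})]$, which is nonnegative. Hence
$\Phi(q)$ is a supermartingale, and the claim follows.
\end{proof}

\section{Algorithm}\label{sec:alg}

The results of Section~\ref{sec:exist} suggest routing jobs at random
according to \eqref{eq:LP}, and re-solving whenever a level rises. This
works for jobs that are small relative to the current level. Large jobs
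must instead be postponed and rounded together, and some of them will then
fail to fit. We will show that the jobs left over look like a sparse random
sample. In the next pass, this sparsity allows larger jobs to be routed at
random. The required notion of sparsity is the following.

\begin{definition}
A random set $U$ of jobs is \emph{$\rho$-hidden} given a $\sigma$-field
$\mathcal G$ if $\PP(j\in U\mid\mathcal G,\ U\setminus\{j\})\le\rho$ for
every job $j$.
\end{definition}

Put $g:=R+3$ and $N:=2^{R+1}mg$. A pass has parameters $\rho,\gamma,a,\kappa$
with $a\le N$ and $\varepsilon:=2^{-\kappa\gamma}\le1/4$. A pair $(i,j)$ is
\emph{light at level $r$} if $\theta_rb^r_{ij}\le\gamma$, and \emph{heavy}
otherwise. The pass starts from the current scores and levels.

\medskip
\noindent\textbf{Procedure} $\textsc{Pass}(U;\rho,\gamma,a,\kappa)$.
\begin{enumerate}
\item For each of the $n$ jobs, draw an independent uniform $V_j\in[0,1]$,
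set $\Pi_j:=1$, and declare $j$ unpicked. Let $D:=\{j:V_j\le2^{-a/2}\}$.

\item Perform \emph{sweeps} until $N$ of them are complete. At the start of
a sweep, if $v(u)=1$, then \emph{fail} and return $(\emptyset,D)$. Otherwise
compute an optimal solution $x$ of \eqref{eq:LP}. Go through all pairs
$(i,j)$ in a fixed order. If $j$ is unpicked and $(i,j)$ is light at level
$r=u_i$, make the following \emph{step}.
\begin{enumerate}
\item Put $h:=ax_{ij}/N$ and multiply $\Pi_j$ by $1-h$. If now $V_j>\Pi_j$,
declare $j$ picked, and in that case run $j$ on $i$ if $j\in U$.
\item Let $\hat Y$ be the truncated size observed, or $0$ if no job was
run. Add $\theta_r(\hat Y-h\rho2^\gamma b^r_{ij})$ to $\log Z_i$.
\item If $u_i$ has risen, abandon the sweep. It does not count as complete.
\end{enumerate}

\item Let $\bar x_{ij}$ be the average, over the $N$ complete sweeps, of
$x_{ij}\one\{(i,j)\text{ is heavy at level }u_i\}$. Let $H$ be the set of
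unpicked $j\in U$ with $\sum_i\bar x_{ij}\ge1/2$. If $\bar x_{ij}>0$, let
$r_{ij}$ be the least level at which $(i,j)$ is heavy, and put
$w_{ij}:=b^{r_{ij}}_{ij}$. Apply Lemma~\ref{lem:ST} to the jobs of $H$, with
fractions $\bar x_{ij}/\sum_{i'}\bar x_{i'j}$, sizes $w_{ij}$ and costs
$e_{ij}$.

\item Each machine runs the jobs it received in Stage~3 in nonincreasing
order of $r_{ij}$. It stops as soon as their total truncated size exceeds
$15(1+\kappa)$.

\item Let $U'$ consist of the jobs of $H$ that were not run, together with
a \emph{noise set} that contains each of the $n$ jobs independently with
probability $2\varepsilon$. Return $(U',D)$.
\end{enumerate}

We call the five numbered items \emph{stages}. Every abandoned sweep raises
a level, and a level $R+1$ causes failure. So at most $mR+1\le N$ sweeps are
abandoned, and a pass has at most $2N$ sweeps.

Suppose that the pass does not fail. Then every job of $U$ is run or lies
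in $U'\cup D$. Indeed, if $j\in U$ is unpicked and not in $H$, then the
values $h$ in its steps add up to at least $a/2$. Thus
$V_j\le\Pi_j\le2^{-a/2}$.

To analyze Stage~2, we use a filtration that does not reveal $U$ in advance.
Given a $\sigma$-field $\mathcal G$, the \emph{record} consists of
$\mathcal G$, the picks so far, the membership in $U$ of the picked jobs,
and the sizes observed in this stage.

\begin{lem}\label{lem:sweep}
Suppose that $\mathcal G$ determines the initial scores and levels, that
$U$ is $\rho$-hidden given $\mathcal G$, and that the random draws of the
pass are independent of $(\mathcal G,U)$. Given the record, a step on
$(i,j)$ runs the job with probability at most $h\rho$, and it satisfies
$\E[Z_i'\mid\text{record}]\le Z_i$.
\end{lem}

\begin{proof}
The record determines the pair $(i,j)$ and the number $h$. Given the
record, $V_j$ is uniform on $[0,\Pi_j]$, so $j$ is picked with probability
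$h$. Until $j$ is picked, its membership in $U$ is never inspected. The
record and the event of picking $j$ are therefore determined by
$\mathcal G$, $U\setminus\{j\}$ and the draws of the pass. Given these,
$j\in U$ has probability at most $\rho$. This proves the first claim.

Put $z:=\theta_rb^r_{ij}\le\gamma$. The size is a fresh sample, and
$2^z-1\le z2^\gamma\ln2$. Hence
\[
\E[2^{\theta_r\hat Y}\mid\text{record}]\le1+h\rho(2^z-1)
\le\exp(h\rho z2^\gamma\ln2)=2^{\theta_rh\rho2^\gamma b^r_{ij}},
\]
which is the second claim.
\end{proof}

The next lemma shows that Stages~4 and~5 restore the hypothesis of
Lemma~\ref{lem:sweep}, with a density that we can make much smaller.

\begin{lem}\label{lem:batch}
Let $\mathcal G'$ be generated by $\mathcal G$, $U$, and everything that
happens in the pass before Stage~4. Then $U'$ is $6\varepsilon$-hidden given
$\mathcal G'$. Stage~4 adds at most $15(1+\kappa)+1$ to each truncated load.
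Given $\mathcal G'$, its expected total excess is at most $2\tau v(u)$,
where $u$ is the current level vector.
\end{lem}

\begin{proof}
Condition on $\mathcal G'$. We may assume that the pass has not failed. If
a pair is heavy in a sweep, then $r_{ij}\le u_i$, and so
$w_{ij}\le b^{u_i}_{ij}$. Averaging over the sweeps gives
$\sum_j\bar x_{ij}w_{ij}\le7$. Since $v$ is monotone, it also gives
$\sum_{i,j}\bar x_{ij}e_{ij}\le v(u)$. Normalization at most doubles these
quantities. By Lemma~\ref{lem:ST}, the jobs given to each machine satisfy
$\sum_jw_{ij}\le15$, and the total cost is at most $2v(u)$. This proves the
bound on the excess. The bound on the load follows from the stopping rule.

Fix a machine $i$. The jobs that it does not run form a suffix of its list,
say of length $\ell$. We claim that
\begin{equation}\label{eq:geo}
\PP(\ell\ge s)\le\varepsilon^s\qquad(s\ge1).
\end{equation}
Let $r$ be the value of $r_{ij}$ for the $s$-th job from the end. Each of
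the last $s$ jobs has $w_{ij}>\gamma/\theta_{r_{ij}}\ge\gamma/\theta_r$.
Therefore $\theta_r\ge\gamma s/15$. Each earlier job has $r_{ij}\ge r$, and
so $\beta^r_{ij}\le w_{ij}$. Draw the samples for the whole list in advance,
and let $S$ be the total truncated size of these earlier jobs. Then
$\E2^{\theta_rS}\le2^{15\theta_r}$. By Markov's inequality,
\[
\PP(\ell\ge s)\le\PP\big(S>15(1+\kappa)\big)
\le2^{-15\kappa\theta_r}\le2^{-\kappa\gamma s},
\]
which is \eqref{eq:geo}.

It remains to show that $U'$ is hidden. Its restrictions to the lists of
different machines, and to the individual jobs outside $H$, are
independent. A job outside $H$ lies in $U'$ with probability
$2\varepsilon$. Now let $j$ belong to the list $J$ of some machine, and fix
$T\subseteq J\setminus\{j\}$. Let $\mathcal E$ be the event that $U'$ meets
$J\setminus\{j\}$ exactly in $T$. Let $\varphi>0$ be the probability that
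the noise set meets $J\setminus\{j\}$ exactly in $T$. Considering the case
$\ell=0$, we get $\PP(\mathcal E)\ge(1-\varepsilon)\varphi$.

Suppose instead that $\ell=s$ and that the suffix contains $j$. Then
$\mathcal E$ requires the other $s-1$ jobs of the suffix to lie in $T$, and
it does not constrain their noise. In this case $\mathcal E$ has conditional
probability at most $\varphi(2\varepsilon)^{-(s-1)}$. By \eqref{eq:geo},
\[
\PP(j\text{ is not run}\mid\mathcal E)
\le\frac1{1-\varepsilon}\sum_{s\ge1}\varepsilon^s(2\varepsilon)^{-(s-1)}
=\frac{2\varepsilon}{1-\varepsilon}\le4\varepsilon .
\]
The noise of $j$ itself is independent of $\mathcal E$ and contributes at
most another $2\varepsilon$.
\end{proof}

We now combine the passes into three \emph{phases}. Each phase begins by
resetting all scores to $1$ and all levels to $0$. The passes within a
phase share their scores, and a failed pass ends its phase.

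\medskip
\noindent\textbf{Procedure} $\textsc{Attempt}(\tau)$.
\begin{description}
\item[Phase 1.] Let $(U_1,D_1):=\textsc{Pass}(\text{all jobs};1,1,4g,3g)$.
\item[Phase 2.] Start with $U:=U_1$. For $k=1,\dots,R$, put
$\gamma_k:=2^{k-1}g$, and replace $U$ by the first output of
$\textsc{Pass}(U;2^{-2\gamma_k},\gamma_k,2^{R+1},5)$.
\item[Phase 3.] Do the same, starting with $U:=D_1$.
\item[Cleanup.] If some pass failed, the attempt \emph{fails}. Otherwise
apply the greedy rule to all jobs not yet run in this attempt.
\end{description}

\begin{lem}\label{lem:attempt}
There is an absolute constant $C\ge1$ with the following property. For every
$\tau\ge\Lambda/m$, the attempt fails with probability at most
$3\bar v(\tau)$, and otherwise it runs every job. In either case its maximum
load is at most $CR\tau+G$, where $G\ge0$ and
\[
\E G\le CR\tau\big(\bar v(\tau)+m/W\big).
\]
\end{lem}

\begin{proof}
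First, we check that Lemma~\ref{lem:sweep} applies to every pass. In Phase~1
we have $\rho=1$, so there is nothing to check. Since $g\ge3$,
\[
6\cdot2^{-3g}\le2^{-2\gamma_1},\qquad
6\cdot2^{-5\gamma_k}\le2^{-4\gamma_k}=2^{-2\gamma_{k+1}} .
\]
By Lemma~\ref{lem:batch}, the input of each pass of Phase~2 is thus
$\rho$-hidden given the $\sigma$-field $\mathcal G'$ of the preceding pass.
That $\sigma$-field determines the scores and levels, because Stages~4
and~5 do not change them.

The set $D_1$ contains each job independently with probability
$2^{-2g}=2^{-2\gamma_1}$. Phase~3 depends on the earlier phases only through
$D_1$. We analyze it on its own, starting from the trivial $\sigma$-field,
and the same induction applies.

Within a phase, the records and the $\sigma$-fields $\mathcal G'$ form one
increasing filtration. By Lemmas~\ref{lem:sweep} and~\ref{lem:transfer}, the
final levels of each phase satisfy $\E v(u^{\rm fin})\le\bar v(\tau)$. A
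phase fails only if $v(u^{\rm fin})=1$. This gives the bound on the
probability of failure.

Second, we bound the truncated loads. Fix a phase and a machine $i$. When
$i$ enters level $r\le R$, we have $\log Z_i\ge0$. Before each step at this
level, $\log Z_i<4\theta_{r+1}=8\theta_r$, and a step adds at most
$\theta_r$. So the terms $\hat Y-h\rho2^\gamma b^r_{ij}$ at level $r$ add up
to less than $9$. By \eqref{eq:LP}, the terms $h\rho2^\gamma b^r_{ij}$ add up
to at most $7a\rho2^\gamma/N$ in one sweep. Hence all sweeps of the phase
put a truncated load of at most
\[
9(R+1)+\sum_{\text{passes}}14\,a\rho2^\gamma
\]
on machine $i$. In Phase~1, $a\rho2^\gamma=8g$. In every later pass,
$a\rho2^\gamma=2^{R+1-\gamma_k}\le1$. By Lemma~\ref{lem:batch}, Stage~4 adds
at most $45g+16$ in Phase~1, and at most $91$ in each of the at most $2R$
later passes. The total is $O(R)$, with certainty.

Finally, let $G$ be the total excess in all passes plus the total size run
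in the cleanup. By \eqref{eq:split}, the maximum load is at most
$O(R)\tau+G$. By Lemma~\ref{lem:sweep}, a step has conditional expected
excess at most $\tau h\rho e_{ij}$. Over a sweep, these bounds add up to at
most $\tau a\rho\,v(u^{\rm fin})/N$. Including Stage~4, a pass therefore has
expected excess at most $(2a\rho+2)\tau\bar v(\tau)$. The sum over all passes
is $O(R)\tau\bar v(\tau)$.

A job reaches the cleanup only if it lies in the set $D$ of a pass in
Phase~2 or~3, or in the last set $U'$ of one of these phases. Each set $D$
contains it with probability $2^{-2^R}=1/W$. Each last set $U'$ contains it
with probability at most $2^{-4\gamma_R}\le1/W$. So the expected size run in
the cleanup is at most $2(R+1)\Lambda/W\le2(R+1)\tau m/W$.
\end{proof}

It only remains to search for the threshold.

\begin{thm}\label{thm:main}
There is a randomized adaptive policy $\sigma$, running in expected
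polynomial time, such that
\[
\E M^\sigma=O(\log\log m)\cdot\OPT
\]
for every instance of stochastic load balancing on $m$ unrelated machines.
\end{thm}

\begin{proof}
Take $R:=\lceil\log\log m\rceil$ and $\tau_t:=2^t\Lambda/m$. In round
$t=0,1,\dots$, if $\tau_t\ge\Lambda$, apply the greedy rule to all jobs and
stop. Otherwise call $\textsc{Attempt}(\tau_t)$, and stop if it does not
fail. This procedure runs every job, so it defines a policy as in
Section~\ref{sec:model}. The rounds use independent samples. By
Lemma~\ref{lem:attempt}, round $t$ has expected maximum load at most
$3CR\tau_t$, given that it is reached.

Let $t^*$ be the first index with $\tau_{t^*}\ge20\,\OPT$. By
\eqref{eq:range}, $\tau_{t^*}\le40\,\OPT$. For $t\ge t^*$,
Theorem~\ref{thm:relax} applied to an optimal policy gives
$\bar v(\tau_t)\le1/10+4^{-7}<1/9$. Each such round fails with probability
at most $1/3$. Therefore
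\[
\E M^\sigma\le3CR\Big(\sum_{t\le t^*}\tau_t
+\sum_{t>t^*}3^{-(t-t^*)}\tau_t\Big)
\le12CR\tau_{t^*}\le480\,CR\cdot\OPT .
\]

There are $O(\log m)$ rounds. Each has at most $2R+1$ passes of at most $2N$
sweeps, and each sweep solves one linear program with $mn$ variables. The
numbers $b^r_{ij}$ are needed only to accuracy $1/n$. The quantities $\Pi_j$
and $\log Z_i$ are rationals of polynomial length. The bits of $V_j$ and of
the simulated sizes can be generated on demand. The expected running time
is thus polynomial.
\end{proof}

\begin{remark}
Apart from the $O(\log\log m)$ cost of Phase~1, the ratio has two sources.
A machine can climb through $R$ levels, and a phase needs $R$ passes to
reach density $1/m$. These costs add rather than multiply because the
passes of a phase share their scores. We have not optimized the constants.
\end{remark}

\section{Extensions}\label{sec:ext}

In this section, we consider a risk-averse operator who minimizes the CVaR
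of the makespan. Put $\eta:=1-\alpha$. Theorem~\ref{thm:relax} involves only
the tail of $M^\sigma$, so it applies directly. The search for $\tau$ must
change, however, because an attempt with too small a threshold may produce
too much excess. We estimate $\bar v$ before assigning any job.

\begin{thm}\label{thm:cvar}
For every rational $\alpha\in[0,1)$, there is a randomized adaptive policy
$\sigma$, with expected running time polynomial in the input length and
$1/\eta$, such that
\[
\CVaR_\alpha(M^\sigma)=O\big(\log\log(m/\eta)\big)\cdot\OPT_\alpha .
\]
\end{thm}

\begin{proof}
Take $R:=\lceil\log\log(m/\eta)\rceil$, so that $m/W\le\eta$. Let $M^*$ be the
makespan of a policy attaining $\OPT_\alpha$. Its minimizing threshold in
\eqref{eq:RU} is at most $\OPT_\alpha$, and so
$\E[M^*-\OPT_\alpha]^+\le\eta\,\OPT_\alpha$. If $\tau\ge40\,\OPT_\alpha$, then
$M^*\one\{M^*>\tau\}\le2[M^*-\OPT_\alpha]^+$. Theorem~\ref{thm:relax} now
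gives $\bar v(\tau)\le\eta/10+4^{-7}\eta<\eta/9$.

Consider the thresholds $2^t\Lambda/m$, $t\ge0$, up to the first one that is
at least $40\Lambda/\eta$. For each, estimate $\bar v$ by averaging $v(u)$
over $O(\eta^{-2}\log W)$ samples from $\pi$. By Hoeffding's inequality, all
estimates are accurate within $\eta/100$, except with probability $W^{-4}$.
Let $\tau$ be the least threshold whose estimate is at most $\eta/8$, or the
last threshold if there is none. Repeat $\textsc{Attempt}(\tau)$ until it
succeeds, at most $2^R$ times. If all attempts fail, apply the greedy rule.
Let $M$ be the resulting makespan.

Suppose that the estimates are accurate. Then $\tau\le80\,\OPT_\alpha$ by
\eqref{eq:range}, and $\bar v(\tau)\le\eta/7$. By Lemma~\ref{lem:attempt},
attempt number $t$ is reached with probability at most $(\eta/2)^{t-1}$, and
it has $\E G\le2CR\tau\eta$. All attempts fail with probability at most
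$1/W$. Hence, conditionally on the estimates,
\[
\E[M-CR\tau]^+\le CR\tau\sum_{t\ge2}(\eta/2)^{t-1}
+2CR\tau\eta\sum_{t\ge1}(\eta/2)^{t-1}+\Lambda/W
\le6CR\tau\eta .
\]
If the estimates are inaccurate, we still have
$\tau\le80\Lambda/\eta\le80W\,\OPT_\alpha$. The conditional expectation of
$M$ is then at most $2^R\cdot3CR\tau+\Lambda=O(W^3)\,\OPT_\alpha$. This case
contributes $O(\OPT_\alpha/W)=O(\eta\,\OPT_\alpha)$ to the expectation.

Thus $y:=80CR\cdot\OPT_\alpha$ satisfies $\E[M-y]^+=O(\eta R)\,\OPT_\alpha$.
Substituting this $y$ into \eqref{eq:RU} completes the proof.
\end{proof}

\section{Illustrative Examples}\label{sec:ex}

In this section, we explain the roles of the random levels and of the
postponed jobs. We take $R=\lceil\log\log m\rceil$. The first two examples
cannot be told apart by the usual program of expected loads, although their
optima are far apart.

\begin{example}\label{ex:identical}
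There are $m^2$ jobs. On every machine, each has size $1$ with probability
$1/m$ and size $0$ otherwise. If we always use a least loaded machine, the
makespan is at most the average load plus $1$, so $\OPT\le2$. Non-adaptive
policies have expected makespan $\Omega(\log m/\log\log m)$ \citep{GKNS}.
\end{example}

\begin{example}\label{ex:private}
Modify Example~\ref{ex:identical} by giving each job a home machine, with
$m$ jobs per machine. Away from home, a job has deterministic size $m$.
\end{example}

In both examples, there is an assignment with expected load $1$ on every
machine, and $v(0)=0$ for $\tau=1$. The random levels separate them. Let
$\theta=\theta_r$ be the largest power of two not exceeding $(\log m)/8$, and
take $\tau=\theta/(2\log\theta)$ in Example~\ref{ex:private}. Since
$\delta_r\ge m^{-1/2}$, some machine has level at least $r$ with probability
tending to $1$. Its home jobs have total effective size at least
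\[
\frac m\theta\log\Big(1+\frac{\theta^2-1}{m}\Big)
=(1+o(1))\frac{\theta}{\ln2},
\]
which exceeds $14$ for large $m$. Any solution of \eqref{eq:LP} must then
move at least half of these jobs, at a cost greater than $1$. So
$\bar v(\tau)\to1$, and Theorem~\ref{thm:relax} certifies that
$\OPT=\Omega(\log m/\log\log m)$. This is the correct order, because keeping
every job at home attains it.

The last example shows that re-solving \eqref{eq:LP} and routing at random
would not be enough.

\begin{example}
There are $m$ jobs of deterministic size $1$ on $m$ identical machines, so
$\OPT=1$. For $\tau=1$, the uniform solution $x_{ij}=1/m$ is optimal for
\eqref{eq:LP} at every level vector.
\end{example}

Routing all jobs according to this solution gives an expected makespan of
$\Theta(\log m/\log\log m)$. In Phase~1 of our procedure, a pair is light
only at level $0$. A machine leaves this level after $O(g)$ runs. For the
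rest of the phase, it receives jobs only through the deterministic rounding
of Stage~3.

\section{Conclusion}\label{sec:con}

In this paper, we show that efficient policies can exploit adaptivity in
stochastic load balancing on unrelated machines. Conditioning the occupation
measure of an optimal policy on independent tail events yields a random
linear program that bounds the optimum from below. By re-solving this
program and rounding in passes, we improve the approximation ratio from
$O(\log m/\log\log m)$ to $O(\log\log m)$. The same method applies to the
CVaR of the makespan.

The main question left open is whether a constant ratio is possible. The
only lower bound we know is the factor $3/2$ inherited from the
deterministic problem \citep{LST}. A second direction is the model in which
a size is revealed only as the job is processed, so that waiting for
information takes time. Finally, Lemma~\ref{lem:couple} relies on each
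decision affecting a single machine. It would be interesting to find a
substitute for stochastic routing problems, where one request loads several
resources at once.

\end{document}
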